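\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newtheorem{problem}{Problem}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}_2}
\newcommand\R{\mathbb{R}}
\newcommand\Gr{\mathsf{Gr}}
\newcommand\GL{\mathrm{GL}}
\newcommand\I{\mathrm{I}}
\newcommand\ii{\mathrm{i}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cS{\mathcal{S}}
\newcommand\no{\mathsf{no}}
\newcommand\var{\mathsf{var}}
\newcommand\BL{\mathrm{BL}}
\newcommand\codim{\operatorname{codim}}
\newcommand\eps{\varepsilon}

\title{A Bourgain Junta Theorem for the Binary Grassmann Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Bourgain's junta theorem describes the Boolean functions on the cube whose Fourier weight above level $d$ is much smaller than $1/\sqrt d$. We prove its analog for the Grassmann scheme over $\F$, with the sharp threshold $1/\sqrt d$, in all dimensions, and with error relative to the variance. A Friedgut--Hatami theorem follows. The approximating functions are determined by a sparse family of zooms together with quadratic Gauss sums, such as the Arf invariant of a quadratic form on the input subspace. Our main tool is an invariance principle with no pseudorandomness assumption: conditioned on such data, the low degree part of any bounded function is distributed approximately like a polynomial in Gaussians.
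\end{abstract}

\section{Introduction}
Bourgain's junta theorem~\cite{Bou}, in the sharp form of Kindler, Kirshner and O'Donnell~\cite{KKO}, says that a Boolean function on $\{0,1\}^n$ with Fourier weight at most $\eps/\sqrt d$ above level $d$ is $O(\eps)$-close to a function of $O_{d,\eps}(1)$ coordinates. Majority shows that this threshold cannot be improved. The hypothesis is much weaker than those of the FKN and Kindler--Safra theorems~\cite{FKN,KS}, and the result implies a qualitative form of Friedgut's theorem~\cite{Fri} on functions of bounded total influence. On general product spaces juntas give way to Hatami's pseudo-juntas~\cite{Hat}, and a tail theorem for the biased cube was recently given by Filmus and Minzer~\cite{FM}.

This paper proves a theorem of this strength for the Grassmann scheme, the domain underlying the proof of the $2$-to-$2$ Games Theorem~\cite{KMS}.

\subsection{The Degree Decomposition}
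Let $V=\F^n$, and let $\Gr=\Gr(V,\ell)$ be the set of $\ell$-dimensional subspaces of $V$ with the uniform measure $\mu$. Let $J_{\le d}$ be the span of the functions $L\mapsto 1_{A\subseteq L}$ with $\dim A\le d$, and let $P_{\le d}$ be the orthogonal projection onto it. We write $P_{=d}=P_{\le d}-P_{\le d-1}$ and $W^{>d}[f]=\|f-P_{\le d}f\|_2^2$.

\begin{problem}\label{prob}
Describe the functions $f\colon\Gr\to\{0,1\}$ for which $W^{>d}[f]$ is much smaller than $\var(f)/\sqrt d$.
\end{problem}

Filmus, Li and Minzer~\cite{FLM} proved an FKN theorem: if $\ell$ and $n-\ell$ are large and $W^{>1}[f]/\var(f)$ is small enough, then $f$ or $1-f$ is close to a sum of indicators of points and hyperplanes. They asked about higher degrees. Filmus and Ihringer~\cite{FI} then described the Boolean functions with $W^{>d}[f]=0$. In both settings $f$ turns out to be nearly constant. Under a much weaker hypothesis, global hypercontractivity~\cite{KMS,EKL} provides a zoom (defined below) on which $f$ has noticeable mean. This says nothing when $\E f$ is itself noticeable.

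Problem~\ref{prob} has solutions that are far from constant. One is the event that $L$ meets a random set of $2^{n-\ell}$ points, which resembles OR on the biased cube. Another has no counterpart on the cube: fix a quadratic form on $V$, and ask whether its restriction to $L$ is hyperbolic. We show that these two mechanisms account for all solutions.

\subsection{Main Result}
A \emph{zoom} is a nonempty set $[A,B]=\{L:A\subseteq L\subseteq B\}$. Its \emph{shape} is $(\dim A,\codim B)$, and its \emph{order} is $\dim A+\codim B$. A family of zooms $(Z_j)$, with repetitions allowed, is \emph{$K$-tame} if all orders are at most $K$ and
\[
\sum_{j:\,Z_j\subseteq Y}\mu(Z_j)\le K\mu(Y)\qquad\text{for every zoom }Y.
\]
In particular, the \emph{active set} $\omega(L)=\{j:L\in Z_j\}$ has expected size at most $K$.

A \emph{quadratic function} on a vector space over $\F$ is a real multiple of $1_\Lambda(-1)^Q$, where $\Lambda$ is an affine subspace and $Q$ is a polynomial of degree at most $2$. A \emph{Gauss sum of arity $k$} is a function $S(L)=\sum_{x\in L^k}q(x)$, where $q$ is a quadratic function on $V^k$.

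\begin{definition}
A \emph{quadratic partition of complexity $K$} is given by a $K$-tame family $(Z_j)$ and a Gauss sum $S_j$ of arity at most $K$ for each $j$. Two subspaces lie in the same \emph{cell} if they have the same active set $\omega$ and the same values $(S_j)_{j\in\omega}$. A \emph{quadratic pseudo-junta of complexity $K$} is a Boolean function that is constant on the cells of such a partition.
\end{definition}

Without the Gauss sums, this is a direct analog of Hatami's definition.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for all $d\ge1$ and $\eps>0$ there is $K$ with the following property. For all $n,\ell$ and every $f\colon\Gr(\F^n,\ell)\to\{0,1\}$, some quadratic pseudo-junta $h$ of complexity $K$ satisfies
\[
\Pr[f\ne h]\le C\sqrt d\,W^{>d}[f]+\eps\,\var(f).
\]
\end{thm}

By Markov's inequality we get an analog of the theorems of Friedgut and Hatami.

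\begin{cor}
If $f\colon\Gr\to\{0,1\}$ satisfies $\sum_e e\|P_{=e}f\|_2^2\le B\var(f)$, then $f$ is $\eps\var(f)$-close to a quadratic pseudo-junta of complexity $K(B,\eps)$.
\end{cor}

Behind Theorem~\ref{thm:main} is an invariance principle. A \emph{Gaussian polynomial} is a polynomial in finitely many jointly Gaussian variables. For real random variables, let $\BL(U,U')$ be the supremum of $|\E\varphi(U)-\E\varphi(U')|$ over $1$-Lipschitz functions $\varphi\colon\R\to[-1,1]$.

\begin{thm}\label{thm:inv}
For all $d$ and $\eps>0$ there is $K$ such that for all $n,\ell$ and every $f\colon\Gr\to[-1,1]$ there are a quadratic partition of complexity $K$, and a Gaussian polynomial $p_X$ of degree at most $d$ for each cell $X$, with
\[
\sum_X\mu(X)\,\BL\bigl((P_{\le d}f)|_X,\,p_X\bigr)\le\eps .
\]
\end{thm}

The conclusion of Theorem~\ref{thm:main} also has a linear form. Call a function \emph{$K$-elementary} if it equals $\sum_j1_{Z_j}\phi_j$, where $(Z_j)$ is $K$-tame and each $\phi_j$ is a $[-1,1]$-valued function of at most $K$ Gauss sums of arity at most $K$.

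\begin{prop}\label{prop:elem}
Every quadratic pseudo-junta of complexity $K$ is within $\eps$ in $L_1$ of a $K'$-elementary function, where $K'=K'(K,\eps)$.
\end{prop}

The next result shows that the factor $\sqrt d$ is optimal, and that the linear form is false without Gauss sums.

\begin{prop}\label{prop:ex}
There are sequences of Boolean functions $f,f'$, with $\ell,n-\ell\to\infty$, such that for all fixed $d,K$:
\begin{enumerate}
\item $W^{>d}[f]=O(d^{-1/2})+o(1)$, and $\Pr[f\ne h]=\frac12+o(1)$ for every quadratic pseudo-junta $h$ of complexity $K$.
\item $W^{>d}[f']=O(2^{-d/2})$, and $\|f'-\sum_jc_j1_{Z_j}\|_1\ge\frac16-o(1)$ whenever the $Z_j$ are zooms of order at most $K$ and $\sum_j|c_j|\mu(Z_j)\le K$.
\end{enumerate}
\end{prop}

Our proofs use compactness, and give no explicit bound on $K$.

\subsection{Proof Overview}
As in~\cite{KMS}, we write the low degree part of $f$ in terms of sums $\sum_{x\in L^d}a(x)$, and study the restrictions and partial Fourier coefficients of the tensor $a$. The proof has four steps.

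The first step is a central limit theorem. The sum is asymptotically Gaussian unless $a$ has a large restriction or Fourier coefficient, correlates with a product, or correlates with a quadratic function. The first two obstructions are familiar from product spaces~\cite{MOO,DS}. We detect the third using the inverse theorem for stabilizer states~\cite{ABD,BDH,MT}. The quantity appearing in that theorem plays a related role in the moments of Clifford orbits~\cite{BL}.

The second step shows that these Gaussians are independent of Gauss sums, and the third shows that they are independent of the event that no zoom of a tame family is active. We cannot simply compare moments, because the $k$th moment of a Gauss sum, or of the number of active zooms, may grow like $2^{\Omega(k^2)}$. Instead, we bound a $U^3$ norm in the last few basis vectors of $L$. We then use a sieve, which splits a family of zooms into a part of lower order, a part governed by Gauss sums, and a Poisson part.

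The fourth step is a regularity lemma, which removes the three obstructions by induction on the degree. This gives Theorem~\ref{thm:inv}. Theorem~\ref{thm:main} follows, in the manner of~\cite{KKO}, by applying the Gaussian tail bound on each cell.

\section{Preliminaries}
\subsection{Conventions and Zooms}
If $\min(\ell,n-\ell)\le K$, then the singletons form a $K$-tame family, and Theorems~\ref{thm:main} and~\ref{thm:inv} and Proposition~\ref{prop:elem} are trivial. We therefore argue by contradiction, and work with \emph{sequences} of Grassmannians along which $\ell,n-\ell\to\infty$. All objects depend on a suppressed index, and all limits are taken along a fixed nonprincipal ultrafilter. The notations $O(1),\Omega(1),o(1)$ and the phrase ``for most terms'' refer to it. Orders and arities are always $O(1)$, so we may treat them as constant. ``Tame'' and ``elementary'' mean $O(1)$-tame and $O(1)$-elementary. An estimate that holds for every sequence of choices holds uniformly, since we may make the worst choice in each term.

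We identify $[A,B]$ with $\Gr(B/A,\ell-\dim A)$, and put $p_{y,z}=2^{-(n-\ell)y-\ell z}$. Counting subspaces gives
\begin{equation}\label{eq:zoom}
\mu(Z)=(1+o(1))2^{yz}p_{y,z}\ \text{ for $Z$ of shape $(y,z)$},\qquad
\mu(Y\cap Z)=O\Bigl(\frac{\mu(Y)\mu(Z)}{\mu(Y\vee Z)}\Bigr),
\end{equation}
where $Y\vee Z$ is the smallest zoom containing $Y$ and $Z$. A zoom of bounded order lies in $O(1)$ zooms. Grouping the $Z_j$ according to $Y\vee Z_j$ gives the first assertion below, and the others follow from it.

\begin{fact}
A family of bounded order is tame if and only if $N=\sum_j1_{Z_j}$ satisfies $\E[N\mid Y]=O(1)$ for all zooms $Y$ of bounded order. Hence tameness is preserved by restricting to such a zoom, by taking all intersections of a member of one tame family with a member of another, and by replacing each member with a uniformly tame family inside it. Also, $\E N^k=O_k(\E N)$.
\end{fact}

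Quadratic functions are closed under products and affine substitutions. They are also closed under summing out a bit $u$. Indeed, either $\Lambda$ determines $u$ as an affine function of the other bits, or $\Lambda$ does not involve $u$ and $\sum_u(-1)^{Q_0+u\lambda}=2\cdot1_{\lambda=0}(-1)^{Q_0}$. Thus they are closed under partial Fourier transforms.

\subsection{Tensors}
A \emph{tensor of arity $d$} is a real function on $V^d=V\otimes E$, where $E=\F^d$. Norms and inner products are those of $L_2$ of the uniform probability measure, and $\chi_\xi(u)=(-1)^{\xi(u)}$. Put
\[
\I[a](L)=2^{-\ell d/2}\sum_{x\in L^d}a(x).
\]
This is unchanged by a change of basis in $E$, and $\I[a\otimes b]=\I[a]\I[b]$.

Choose a basis of $E$ and write the variable as $(x,u,w)\in V^y\times V^z\times V^{d-y-z}$. The \emph{slice} of $a$ with \emph{label} $s=(x,\xi)\in V^y\times(V^*)^z$ is
\[
a_s(w)=2^{\ell(z-y)/2}\,\E_u\,\chi_\xi(u)a(x,u,w),\qquad\text{so that}\qquad\|a\|^2=\sum_sp_{y,z}\|a_s\|^2 .
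\]
Its \emph{order} is $y+z$, and its \emph{type} is the flag $\{x=w=0\}\subseteq\{x=0\}$ in $E$. Another basis with the same flag permutes the labels, and alters each slice only by a sign, a change of basis, a translation and multiplication by a character. For a set $\cS$ of labels of one type, $\Pi_\cS$ is the orthogonal projection that keeps the slices in $\cS$ and sets the others to zero. With $Z_s=\{L:x\in L^y,\ \xi\in(L^\perp)^z\}$, Fourier inversion gives
\begin{equation}\label{eq:proj}
\I[\Pi_\cS a]=\sum_{s\in\cS}1_{Z_s}\I[a_s].
\end{equation}
A label is \emph{nondegenerate} if both $x$ and $\xi$ are linearly independent tuples. Then $Z_s$ is empty or is a zoom of shape $(y,z)$.

\begin{definition}
A tensor is \emph{global} if all of its slices, including itself, have norm $O(1)$. A tensor $a$ of positive arity is \emph{$\delta$-uniform} if:
\begin{itemize}
\item[(U1)] every slice of positive order has norm at most $\delta$;
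\item[(U2)] in every basis, $|\langle a,b\otimes c\rangle|\le\delta\|b\|\|c\|$ for all $b,c$ of positive arity;
\item[(U3)] $|\langle a,q\rangle|\le\delta\|q\|$ for every quadratic function $q$.
\end{itemize}
It is \emph{uniform} if it is $o(1)$-uniform and $\|a\|=O(1)$.
\end{definition}

\begin{fact}\label{fact:sec}
Let $V=V'\oplus V''$ with $\dim V''=O(1)$. A tensor $a$ is global (uniform) if and only if all of its sections $x\mapsto a(x+t)$, $t\in(V'')^d$, are global (uniform) on $V'$. Changing $\ell$ by $O(1)$ does not affect either property.
\end{fact}
\begin{proof}
By Fourier inversion on $V''$, sections of slices and slices of sections, of the same type, are bounded linear combinations of one another. Products and quadratic functions are preserved by taking sections and by extending a section by zero.
\end{proof}

On a zoom $Y=[A,B]$ we have $\I[a]|_Y=\I[a^Y]$, where $a^Y(x)=2^{d\dim A/2}\E_{v\in A^d}a(x+v)$ for $x\in(B/A)^d$. Thus $a^Y$ is global, uniform or quadratic whenever $a$ is. Conversely, pulling back to $B$ and extending by zero shows that each Gauss sum on $Y$ is the restriction of one on $\Gr$.

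A uniform matrix $M\in V^\ell$ has full rank with probability $1-o(1)$, and its span is then uniform in $\Gr$. We extend $\I[a]$ to all matrices as $2^{-\ell d/2}\sum_{\alpha\in(\F^\ell)^d}a(M\alpha)$. Let $a_1,\dots,a_k$ have index spaces $E_1,\dots,E_k$, of total dimension $D$. Grouping the $\ell\times D$ matrices $\alpha$ by their row space $R\le\bigoplus E_j$ gives
\begin{equation}\label{eq:mom}
\E_M\prod_j\I[a_j]=\sum_R(1+o(1))\tau_R,\qquad\tau_R=2^{\ell(\dim R-D/2)}\,\E_{x\in V\otimes R}\prod_ja_j(x_j).
\end{equation}
Note that $\tau_R$ is a slice of $\bigotimes a_j$. We also define
\[
\I^\circ[a](M)=2^{-\ell d/2}\sum_{\alpha,\zeta}\widehat a(\zeta)\chi_\zeta(M\alpha),
\]
where $\alpha\in(\F^\ell)^d$ and $\zeta\in(V^*)^d$ both range over linearly independent tuples.

\begin{lemma}\label{lem:top}
We have $\|\I^\circ[a]\|^2\le|\GL_d|\,\|a\|^2$. Moreover, $\I^\circ[a]-\I[a]$ is a linear combination, with bounded coefficients, of $O(1)$ functions $\I[a_s]$ in which $a_s$ is a slice of positive order.
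\end{lemma}
\begin{proof}
Each character of rank $d$ comes from $|\GL_d|$ pairs $(\alpha,\zeta)$, which gives the bound. Apply M\"obius inversion in the subspace lattice to both independence conditions. The term indexed by $H,H'\le E$ averages $a$ over translations by $V\otimes H$, and restricts the row space of $\alpha$ to $H'$. It equals $2^{-\ell\dim(H/(H\cap H'))}\I[a_0]$, where $a_0$ is the slice of type $H\subseteq H+H'$ with label zero. This slice has order zero only for $(H,H')=(0,E)$, whose coefficient is $1$.
\end{proof}

The following lemma, which is close to estimates in~\cite{KMS}, is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:start}
For $f\colon\Gr\to[-1,1]$ there is a sum $g$ of $O(1)$ functions $\I[a]$, with $a$ global of arity at most $d$, such that $\|P_{\le d}f-g\|_2=o(\|f\|_2)$.
\end{lemma}

\subsection{Quoted Results}
The first result is \cite[Lemma 2.8 and Theorem 2.13]{KMS}; see also~\cite{EKL}. It is stated there for matrices, and transfers to $\Gr$ by~\eqref{eq:transfer}.

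\begin{thm}\label{thm:kms}
For all $d$ and $\eps>0$ there are $r$ and $\theta>0$ such that, for large $\ell$ and $n-\ell$, every Boolean $f$ with mean at most $\theta$ on all zooms of order at most $r$ satisfies $\|P_{\le d}f\|_2^2\le\eps\E f$.
\end{thm}

For a tensor $a$ of arity $d$, put $\rho_a(v,\eta)=\E_x\,a(x)a(x+v)\chi_\eta(x)$.

\begin{thm}[{\cite[Theorem 1.1]{MT}; also~\cite{ABD,BDH}}]\label{thm:stab}
If $\|a\|=1$ and $2^{-nd}\sum_{v,\eta}\rho_a(v,\eta)^4\ge\gamma$, then $|\langle a,q\rangle|\ge c(\gamma)>0$ for some quadratic function $q$ of norm $1$.
\end{thm}
The cited theorem gives a complex stabilizer state, whose real and imaginary parts are quadratic functions.

\begin{thm}[Balog--Szemer\'edi--Gowers and Ruzsa; see~\cite{TV}]\label{thm:bsg}
If $\cS\subseteq\F^m$ contains at least $\gamma|\cS|^3$ quadruples summing to zero, then some affine subspace $\Lambda$ has $|\Lambda|=O_\gamma(|\cS|)$ and $|\Lambda\cap\cS|=\Omega_\gamma(|\cS|)$.
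\end{thm}

\begin{thm}[\cite{KKO}]\label{thm:kko}
A Boolean function $F$ on Gaussian space has Hermite weight $\Omega(\var(F)/\sqrt d)$ above degree $d$, with an absolute implied constant.
\end{thm}

\section{Proof of Main Result}
\subsection{A Central Limit Theorem}
When the variables of a tensor are split into two groups, we view it as a kernel, with operator norm $\|\cdot\|_{\rm op}$ and Schatten $4$-norm $\|\cdot\|_{S_4}$. We write $\pi_j$ for the projection onto $E_j$.

\begin{lemma}\label{lem:tri}
Let $a,b,c$ be tensors and $R\le E_1\oplus E_2\oplus E_3$. Let $a'$ be the slice of $a$ of type $R\cap E_1\subseteq\pi_1R$ with label zero, and define $b',c'$ likewise. For suitable bases and some $y,z$,
\[
\tau_R=\sum_{s\in V^y\times(V^*)^z}p_{y,z}\,\E\bigl[a'_s(w_{12},w_{13})\,b'_s(w_{12},w_{23})\,c'_s(w_{13},w_{23})\bigr].
\]
In particular, $|\tau_R|\le\max_s\|a'_s\|_{\rm op}\|b'\|\|c'\|$.
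\end{lemma}
\begin{proof}
The images of the $E_j^*$ are three subspaces that span $R^*$. By Dedekind's classification of triples of subspaces, $R$ has groups of coordinates $v_j,w_{jk},x,u,u'$ in which the three tensors read
\[
(v_1,w_{12},w_{13},x,u),\qquad(v_2,w_{12},w_{23},x,u'),\qquad(v_3,w_{13},w_{23},x,u+u').
\]
Let $y,z$ be the lengths of $x,u$. Then
\[
2\dim R-D=z-y+\sum_j\bigl(\dim(R\cap E_j)-\codim\pi_jR\bigr).
\]
Averaging over the $v_j$ therefore produces $a',b',c'$ and leaves a factor $2^{\ell(z-y)/2}$. Fourier expansion in $u,u'$ gives the formula, and Cauchy--Schwarz gives the bound.
\end{proof}

\begin{cor}\label{cor:prod}
A tensor product of global tensors is global. Hence, by~\eqref{eq:mom}, all moments of $\I[a]$ are bounded when $a$ is global.
\end{cor}
\begin{proof}
Translating $a,b$ and multiplying them by characters, it suffices to consider a slice of $a\otimes b$ with label zero, say of type $H\subseteq H'$. Its inner product with a unit tensor $c$ is $\tau_R$ for $R=\{(e,e+H):e\in H'\}$. Here $c'=c$, so Lemma~\ref{lem:tri} gives $\tau_R=O(1)$.
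\end{proof}

For a pair $\Sigma=(H,H')$ with $H\le E$ and $H'\le E^*$, put
\[
m_a(\Sigma)=p_{\dim H,\dim H'}\sum_{v\in V\otimes H,\ \eta\in V^*\otimes H'}\rho_a(v,\eta)^2 .
\]
Choose coordinates $(x,u,w,w')$ such that $H$ is spanned by the directions $u,w$, and $H'$ by the functionals $x,w$. Applying Parseval's identity in $\eta$, and then in the translation of $u$, gives
\begin{equation}\label{eq:S4}
m_a(\Sigma)=\sum_sp_{y,z}\|a_s\|_{S_4}^4\le\|a\|^2\max_s\|a_s\|_{\rm op}^2,
\end{equation}
where $a_s$ is a kernel in $(w,w')$. Together with Theorem~\ref{thm:stab}, this yields the following.

\begin{lemma}\label{lem:weyl}
Let $a$ be uniform. Then $m_a(\Sigma)=\|a\|^4$ if $\Sigma$ is $(0,0)$ or the full pair $(E,E^*)$, and $m_a(\Sigma)=o(1)$ otherwise. Moreover, $2^{-nd}\sum\rho_a^4=o(1)$.
\end{lemma}

Next we show that a product of uniform tensors has only the obvious approximate factorizations.

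\begin{lemma}\label{lem:pure}
Let $b=a_1\otimes\dots\otimes a_k$ with all $a_j$ uniform, and let $\bigoplus E_j=E'\oplus E''$. If the corresponding kernel has $\|b\|_{\rm op}=\Omega(1)$, then $E'$ is the sum of some of the $E_j$, and $E''$ is the sum of the others.
\end{lemma}
\begin{proof}
Let $\Sigma=(E',(E'')^\perp)$, so that $m_b(\Sigma)=\|b\|_{S_4}^4=\Omega(1)$. Let $\pi_j$ act on both members of a pair, and set $\Sigma_0=\Sigma$ and $\Sigma_j=\Sigma_{j-1}\cap\ker\pi_j$.

We have $\rho_b=\prod\rho_{a_j}$. The function $\rho_a^2$ is positive definite: it is a diagonal matrix coefficient, at the kernel $a\otimes a$, of the action of translations and characters by conjugation. So its sum over a coset is at most its sum over the corresponding subgroup. Summing over the components $k,k-1,\dots,1$ in turn gives
\[
m_b(\Sigma)\le\prod_jm_{a_j}(\pi_j\Sigma_{j-1}).
\]
By Lemma~\ref{lem:weyl}, each $\pi_j\Sigma_{j-1}$ is zero or full. Hence $\Sigma$ projects bijectively onto the components in a set $\mathcal B\subseteq[k]$.

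Suppose that $\pi_j\Sigma\ne0$ for some $j\notin\mathcal B$. Repeating the argument with $j$ ordered first gives a second such set $\mathcal B'$, which contains $j$. Put $F_1=\prod_{t\in\mathcal B}|\rho_{a_t}|$ and $F_2=|\rho_{a_j}|\prod_{t\in\mathcal B'}|\rho_{a_t}|$, so that $\rho_b^2=O(F_1F_2)$. Sum over the pairs $(v,\eta)$ that occur in $m_b(\Sigma)$. By the two bijections and Lemma~\ref{lem:weyl}, $\sum F_1^2=O(2^{n\dim E'})$ and $\sum F_2^2=o(2^{n\dim E'})$. Cauchy--Schwarz gives $m_b(\Sigma)=o(1)$, a contradiction. Thus $\Sigma$ consists exactly of the components in $\mathcal B$.
\end{proof}

\begin{thm}\label{thm:clt}
If $a_1,\dots,a_k$ are uniform, then $(\I[a_j])_j$ converges in moments and in distribution to a centered Gaussian vector. Tensors of different arities have covariance zero, and tensors $a,a'$ of arity $d$ have covariance $\lim\sum_{\gamma\in\GL_d}\langle a,a'\circ\gamma\rangle$.
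\end{thm}
\begin{proof}
We show by induction on $k$ that $\tau_R=o(1)$ unless $R$ is a direct sum of graphs of isomorphisms $E_j\to E_{j'}$ along a perfect matching. Repetitions among the $a_j$ are allowed, so~\eqref{eq:mom} then gives Wick's formula for all mixed moments.

Suppose that $|\tau_R|=\Omega(1)$. Let $m\ge0$ be maximal such that $R$ projects onto $E_1\oplus\dots\oplus E_m$ and intersects it trivially. Clearly $m<k$. Apply Lemma~\ref{lem:tri} with $a=a_{m+1}$, $b=a_1\otimes\dots\otimes a_m$, and $c$ the product of the rest. Then $b'=b$, and $\|c'\|=O(1)$ by Corollary~\ref{cor:prod}.

By (U1), $a'=a$ and $y=z=0$. By (U2), one of the groups $w_{12},w_{13}$ is empty. If $w_{12}$ were empty, then $m$ would not be maximal. Hence
\[
\tau_R=\E[a(w_{12})\,b(w_{12},w_{23})\,c'(w_{23})].
\]
By Lemma~\ref{lem:pure}, $w_{12}$ parametrizes the variables of some of $a_1,\dots,a_m$, and $w_{23}$ those of the others. By (U2) for $a$, the first group consists of a single $a_j$. So $R$ is the direct sum of the graph of an isomorphism $E_j\to E_{m+1}$ and a subspace $R'$ of the remaining components, with $|\tau_{R'}|=\Omega(1)$. Induction completes the proof.
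\end{proof}

A \emph{uniform sum} is a function $G=\sum_{d=1}^{O(1)}\I[a_d]$ with $a_d$ uniform of arity $d$. By averaging we may take $a_d$ to be $\GL_d$-invariant. We then put $\sigma^2=\sigma^2(G)=\sum_d|\GL_d|\,\|a_d\|^2$.

\subsection{Independence from Gauss Sums}
\begin{lemma}\label{lem:fiber}
Let $G$ be a uniform sum, and let $\phi$ be a $[-1,1]$-valued function of $O(1)$ Gauss sums. Then $\E[\phi\,(e^{\ii G}-e^{-\sigma^2/2})]=o(1)$.
\end{lemma}
\begin{proof}
Fix $t$ and write $M=(M_0,x)$ with $x\in V^t$. Obtain $G'$ from $G$ by deleting the terms $a_d(M\alpha)$ in which the last $t$ rows of $\alpha$ vanish. Sample $v_1,v_2,v_3\in V^t$, and put $G'_\kappa=G'(M_0,x+\kappa\cdot v)$ for $\kappa\in\{0,1\}^3$.

We claim that these eight variables are asymptotically independent. In $V^+=V\oplus\F^{4t}$, append zero to each column of $M_0$, and append distinct standard basis vectors to the $4t$ columns of $(x,v_1,v_2,v_3)$. The span of the resulting vectors is $o(1)$-close in total variation to a uniform element of $\Gr(V^+,\ell+3t)$. On this Grassmannian, $G'_\kappa$ is given by the tensors
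\[
2^{3td/2}a_d(u)\,1_{\beta\in B_\kappa},\qquad(u,\beta)\in V^d\times(\F^{4t})^d,
\]
where $B_\kappa$ is the set of nonzero $d$-tuples from the subspace $(1,\kappa)\otimes\F^t$. These tensors are uniform by Fact~\ref{fact:sec}. The sets $B_\kappa$ are disjoint and $\GL_d$-invariant, so the claim follows from Theorem~\ref{thm:clt}. Replacing $B_\kappa$ with $\{0\}$ shows that $G-G'$ is asymptotically a centered Gaussian of variance $O(2^{-t})$.

Let $\Phi=e^{\ii G'}-\E e^{\ii G'}$. By the claim, $\E_{M_0}\|\Phi(M_0,\cdot)\|_{U^3}^8=o(1)$.

For fixed $M_0$, a Gauss sum of arity $k$ has the form $\sum_{\beta\in(\F^t)^k}q_{M_0}(x\beta)$, where $q_{M_0}(u)=\sum_\alpha q(M_0\alpha+u)$ is quadratic. Thus $\phi(M_0,\cdot)$ is a bounded function of $O_t(1)$ functions of the form $1_\Lambda(-1)^Q$. These take values in $\{0,\pm1\}$, so $\phi(M_0,\cdot)$ is a polynomial in them whose coefficients have absolute sum $O_t(1)$. Each monomial is an average of quadratic phases, and the correlation of any function with a quadratic phase is at most its $U^3$ norm. Hence $\E[\phi\Phi]=o(1)$. Letting $t\to\infty$ finishes the proof.
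\end{proof}

\begin{lemma}\label{lem:blind}
If $G$ is a uniform sum and $h$ is elementary, then $\E[h\,(e^{\ii G}-e^{-\sigma^2/2})]=o(1)$.
\end{lemma}
\begin{proof}
Write $h=\sum1_{Z_j}\phi_j$, and apply Lemma~\ref{lem:fiber} on each $Z_j$. It remains to show that $\sigma^2(G|_{Z_j})$ is close to $\sigma^2$ for all $j$ outside a set of total measure $o(1)$. For $Y=[A,B]$ and $a=a_d$,
\[
\|a^Y\|^2=\sum_{v\in A^d,\ \eta\in(B^\perp)^d}\rho_a(v,\eta),\qquad\rho_a(0,0)=\|a\|^2.
\]
Fix $\theta>0$. Call $L$ bad if, for some $d$, a nonzero pair $(v,\eta)\in L^d\times(L^\perp)^d$ has $|\rho_{a_d}(v,\eta)|\ge\theta$. Grouping the pairs by the minimal $\Sigma$ that contains them, \eqref{eq:zoom} and Lemma~\ref{lem:weyl} give
\[
\Pr[L\text{ is bad}]\le O(1)\sum_d\Bigl(\theta^{-2}\sum_{\Sigma\text{ not zero or full}}m_{a_d}(\Sigma)+\theta^{-4}2^{-nd}\sum\rho_{a_d}^4\Bigr)=o(1).
\]
A zoom $Z_j$ containing a good $L$ has variance $\sigma^2+O(\theta)$. The remaining zooms have total measure at most $\E[N1_{\rm bad}]$, which is $o(1)$ because $\E N^2=O(1)$.
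\end{proof}

\subsection{The Sieve}
Let $\no(\cZ)$ be the indicator of the event that $L$ lies in no member of $\cZ$.

\begin{lemma}\label{lem:sieve}
For all $k,K,\eps$ there is $K'$ such that, for every $K$-tame family $\cZ$ of order at most $k$, the function $\no(\cZ)$ is within $\eps$ in $L_1$ of a $K'$-elementary function.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. As before, it suffices to treat a sequence of families. We may assume that there are no repetitions and no member of order zero. Fix a nondegenerate label for each member.

\medskip\noindent\emph{Splitting the family.}
Call a zoom $Y$ of positive order an \emph{$m$-root} if the members strictly contained in $Y$ have total measure at least $\mu(Y)/m$. Let $\cZ^{(m)}$ consist of the members strictly contained in an $m$-root. These families increase with $m$. If $m\to\infty$ slowly enough along the sequence, the total measure of $\cZ^{(m)}$ tends to the supremum of its limits for fixed $m$. So, after discarding total measure $\eps$, we have $\cZ=\cZ_1\cup\cZ'$, where $\cZ_1=\cZ^{(m)}$ for a fixed $m$ and
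\begin{equation}\label{eq:spread}
\sum_{Z\in\cZ',\ Z\subsetneq Y}\mu(Z)=o(\mu(Y))\qquad\text{for every zoom $Y$ of positive order.}
\end{equation}
Call a subfamily \emph{linear} if its members have a common shape, and its set of labels $\cS$ lies in an affine subspace $\Lambda$ with $|\Lambda|=O(|\cS|)$. Apply the same exhaustion to an increasing chain of finite unions of linear subfamilies of $\cZ'$ whose limiting measures approach the supremum. After discarding another $\eps$, we have $\cZ'=\cZ_2\cup\cZ_3$. Here $\cZ_2$ is a union of $O(1)$ linear families, and every linear subfamily of $\cZ_3$ has total measure $o(1)$. Below, $J$ is a large constant.

\medskip\noindent\emph{The rooted part.}
The $m$-roots have order at most $k-1$. They form a tame family, since each member of $\cZ$ lies in $O(1)$ zooms. Splitting according to the set $\omega$ of active roots, whose intersection we denote by $Y_\omega$, gives
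\[
\no(\cZ_1)=\sum_\omega1_{Y_\omega}\no(\cZ_\omega).
\]
Here $\cZ_\omega$ consists of the intersections with $Y_\omega$ of the roots outside $\omega$, and of the members of $\cZ_1$ contained in a root from $\omega$. As a family in the Grassmannian $Y_\omega$, it is tame and has order at most $k-1$. Keeping only $|\omega|\le J$ gives a Boolean function with error $O(1/J)$, and the corresponding $Y_\omega$ form a tame family.

\medskip\noindent\emph{The linear part.}
Consider one linear family, of shape $(y,z)$, and put $\Lambda(L)=\{s\in\Lambda:L\in Z_s\}$. The size of this set is a Gauss sum, since
\[
|\Lambda(L)|=2^{-\ell z}\sum_{(x,u)\in L^{y+z}}\ \sum_\xi1_\Lambda(x,\xi)\chi_\xi(u).
\]
We check that the nonempty $Z_s$, for nondegenerate $s\in\Lambda$, form a tame family. If $Y$ has shape $(y',z')$, then $Z_s\subseteq Y$ forces $\pi s$ to be a fixed label of $Y$, for one of $O(1)$ maps $\pi$ that take independent linear combinations of $x$ and of $\xi$. The nonempty fibers of $\pi$ on $\Lambda$ all have size $|\Lambda|/|\pi\Lambda|=O(|\cS|/|\pi\cS|)$. This is $O(p_{y',z'}/p_{y,z})$ because $\cZ$ is tame.

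Let $N_\Lambda$ be the counting function of this family. Suppose that the affine space $\Lambda(L)$ meets $\cS$. Then the product of some maximal minor of $x$ and some maximal minor of $\xi$ is a nonzero polynomial of degree at most $k$ on $\Lambda(L)$. It is nonzero on at least a $2^{-k}$ fraction of the points, so $|\Lambda(L)|\le2^kN_\Lambda(L)$. Consequently, the indicator that no member of the linear family is active differs, with probability $O(1/J)$, from the Boolean function
\[
1-\sum_{F\subseteq\Lambda:\ |F|\le J,\ F\cap\cS\ne\emptyset}1_{F\subseteq\Lambda(L)}\cdot1_{|\Lambda(L)|=|F|}.
\]
Each nonempty event $F\subseteq\Lambda(L)$ is a zoom of bounded order, and at most $(2^kN_\Lambda)^J$ of these events occur. So the displayed function is elementary.

\medskip\noindent\emph{The Poisson part.}
Give each $Z\in\cZ_3$ the weight $\nu(Z)=\mu(Z)$, and let $\lambda\le K$ be the total weight. For members with labels $s=(x,\xi)$ and $s'=(x',\xi')$, let $\kappa(Z,Z')$ equal $2^{yz'+y'z}$ if $\xi'$ annihilates $x$ and $\xi$ annihilates $x'$, and $0$ otherwise. We claim that
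\begin{equation}\label{eq:cut}
\int(\kappa(Z,Z')-1)\,\psi(Z)\psi'(Z')\,d\nu\,d\nu=o(1)\qquad\text{whenever }|\psi|,|\psi'|\le1.
\end{equation}
For given shapes, $\kappa-1$ is a sum of $O(1)$ kernels $(-1)^{\langle\pi s,\pi's'\rangle}$. Here $\pi s\in\Gamma=V^r\times(V^*)^{r'}$ consists of $r$ independent combinations of $x$ and $r'$ of $\xi$, with $(r,r')\ne(0,0)$, and $\pi's'\in\Gamma^*$ is similar.

Suppose that one of these kernels contributes $\Omega(1)$. Push $\psi\nu$ and $\psi'\nu$ forward to functions $\phi$ on $\Gamma$ and $\phi'$ on $\Gamma^*$. Their absolute sums are $O(1)$. By tameness, $|\phi|=O(p)$ and $|\phi'|=O(p')$, where $p=p_{r,r'}$ and $p'=p_{r',r}$. Note that $pp'=1/|\Gamma|$. With $\tilde\phi(v)=\sum_u\phi(u)(-1)^{\langle u,v\rangle}$ we have $\sum|\phi'||\tilde\phi|=\Omega(1)$. By H\"older's inequality, both $\sum\tilde\phi^2$ and $\sum\tilde\phi^4$ are $\Omega(1/p')$. Equivalently,
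\[
\sum_u\phi(u)^2=\Omega(p),\qquad\sum_{u_1+\dots+u_4=0}\ \prod_j\phi(u_j)=\Omega(p).
\]
The first estimate gives $\max|\phi|=\Omega(p)$, so $\pi$ is bijective by~\eqref{eq:spread}. The second then shows that the $O(1/p)$ labels of members of this shape contain $\Omega(p^{-3})$ additive quadruples. Theorem~\ref{thm:bsg} yields a linear subfamily of $\cZ_3$ of total measure $\Omega(1)$. This contradiction proves~\eqref{eq:cut}.

Call a tuple of members \emph{independent} if the concatenation of their labels is nondegenerate. By~\eqref{eq:zoom}, such a tuple satisfies $\mu(\bigcap Z_j)=(1+o(1))\prod\mu(Z_j)\prod_{j<j'}\kappa(Z_j,Z_{j'})$. Since $\kappa$ is nonnegative and bounded, we can extend the sum to all tuples and use~\eqref{eq:cut} to replace its occurrences with $1$, one at a time. This gives
\begin{equation}\label{eq:poi}
\sum_{(Z_1,\dots,Z_J)\text{ independent}}\mu(Z_1\cap\dots\cap Z_J)\le\lambda^J+o(1).
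\end{equation}

We now use inclusion--exclusion, in the manner of Whitney's broken circuit theorem. Order $\cZ_3$, and let $h_Z$ indicate that no member smaller than $Z$ is active. Then
\[
\no(\cZ_3)=1-\sum_Z1_Zh_Z,\qquad h_Z=1-\sum_{Z'<Z}1_{Z'}h_{Z'}.
\]
Iterate to depth $J$. Along the way, delete a term $1_{Z_1\cap\dots\cap Z_j}h_{Z_j}$ whenever some $Z'<Z_j$ contains $Z_1\cap\dots\cap Z_j$; such a term is identically zero. The terms of depth less than $J$ form an elementary function.

The remainder has $L_1$ norm at most $\sum\mu(Z_1\cap\dots\cap Z_J)$, where the sum is over $Z_1>\dots>Z_J$ such that no $Z_{j+1}$ contains $Y_j=Z_1\cap\dots\cap Z_j$. If such a tuple is not independent, then some $Y_j\vee Z_{j+1}$ has positive order and strictly contains $Z_{j+1}$. By~\eqref{eq:zoom}, \eqref{eq:spread} and tameness, these tuples contribute $o(1)$. By~\eqref{eq:poi}, the others contribute at most $\lambda^J/J!+o(1)$.

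\medskip\noindent\emph{Combining the parts.}
Multiply the approximations. All but the last are Boolean, so their errors add. For large $J$, we find that $\no(\cZ)$ is within $3\eps$ of a sum $\sum_Y1_Y\phi_Y\no(\cZ_Y)$ over a tame family. Each $\phi_Y$ is a bounded function of $O(1)$ Gauss sums, and the $\cZ_Y$ are uniformly tame families of order at most $k-1$ in $Y$. Apply the induction hypothesis inside each $Y$, and rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elem}]
On $Z_\omega=\bigcap_{j\in\omega}Z_j$, the event $\omega(L)=\omega$ says that no member of a tame family is active. Split the pseudo-junta according to $\omega$, discard the sets with $|\omega|>2K/\eps$, and apply Lemma~\ref{lem:sieve} inside each remaining $Z_\omega$.
\end{proof}

\subsection{The Regularity Lemma}
Call a label $s$ \emph{$\theta$-heavy} for $a$ if $\|a_s\|\ge\theta$. Let $\beta_k$ be the largest norm of a slice of $a$ of order between $1$ and $k-1$, or $0$ if there is none.

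\begin{lemma}\label{lem:clean}
Let $\cS$ be a set of $\theta$-heavy labels of one type, of order $k\ge1$. Every slice $s'$, of any type and of order $k'$, satisfies
\[
\|(a-\Pi_\cS a)_{s'}\|\le\|a_{s'}\|+\theta^{-1}\max(\|\Pi_\cS a\|,\beta_k)\max(\|a\|,\beta_{k'}).
\]
\end{lemma}
\begin{proof}
Two flags have a common adapted basis. In this basis, each type either fixes the value of a coordinate, fixes its frequency, or leaves it free. Split the coordinates fixed by the type of $\cS$ into three sets: $C$ (fixed in the same way by $s'$), $D$ (fixed in the other way) and $F$ (free for $s'$). Let $R$ be the remaining coordinates fixed by $s'$. We write $p_D,p_F$ for the corresponding weights $p_{y,z}$.

If $D$ is empty, then $(a-\Pi_\cS a)_{s'}$ is an orthogonal projection of $a_{s'}$, and we are done. Otherwise, Fourier inversion shows that the slice of $(\Pi_\cS a)_{s'}$ at $s_F$ is
\[
\sum_{s_D:\ (s'_C,s_D,s_F)\in\cS}\pm\,p_D\,a_{s'_C,s_D,s_F,s'_R}.
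\]
By heaviness, the weights $p_D$ in this sum add up to at most $\iota=\theta^{-2}\max(\|\Pi_\cS a\|,\beta_k)^2$. Apply Cauchy--Schwarz, and sum over $s_F$ with weight $p_F$. This gives $\|(\Pi_\cS a)_{s'}\|^2\le\iota\|a_{s'_C,s'_R}\|^2$, and the last slice has order less than $k'$.
\end{proof}

Sequences of tensors of arity $d$ and norm $O(1)$, taken modulo those of norm $o(1)$, form a Hilbert space (the ultraproduct). Let $\mathbf G_d$ be the closure of the global tensors in this space. We call the following tensors \emph{structured}:
\begin{itemize}
\item[(S1)] $\Pi_\cS b$, where $b$ is global, $\theta>0$ is fixed, and $\cS$ is the set of nondegenerate $\theta$-heavy labels of $b$ of one type of positive order;
\item[(S2)] $b\otimes c$ in some basis, where $b,c$ are global of positive arity;
\item[(S3)] global quadratic functions.
\end{itemize}
They are all global, by Lemma~\ref{lem:clean} and Corollary~\ref{cor:prod}.

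\begin{lemma}\label{lem:span}
For $d\ge1$, every $r\in\mathbf G_d$ that is orthogonal to all structured tensors is represented by a uniform tensor.
\end{lemma}
\begin{proof}
\emph{(U2).} Contracting some variables of a global tensor against a tensor of norm $O(1)$ gives a global tensor. So the contraction of $r$ with a global $b$ lies in the closure of the global tensors. It is also orthogonal to all of them, and hence vanishes. The same reasoning now shows that the contraction of $r$ with any $c$ of norm $O(1)$ vanishes.

\emph{(U3).} Let $q$ be quadratic, of norm $1$, and not global. For each type, the function $(s,w)\mapsto q_s(w)$ is quadratic, so the nonzero slices have a common norm $\lambda$. For some type, $\lambda\to\infty$. Then every global $b$ satisfies $|\langle b,q\rangle|\le O(1)\sum_sp_{y,z}\|q_s\|^2/\lambda=o(1)$. Thus $q$ is orthogonal to $\mathbf G_d$.

\emph{(U1).} Fix a type of positive order and $\theta>0$, and let $\cS$ be the set of $\theta$-heavy labels of any representative of $r$. We first show that $\|\Pi_\cS r\|=o(1)$. Take a global $b$ with $\|r-b\|\le\eta$, and let $\cS'$ be its set of $\theta/2$-heavy labels. Every degenerate label refines one of the $O(1)$ slices of order one with label zero, so these labels carry $o(1)$ of $\|b\|^2$. Hence $\langle r,\Pi_{\cS'}b\rangle=o(1)$, which gives $\|\Pi_{\cS'}b\|\le\eta+o(1)$. On $\cS\setminus\cS'$ we have $\|r_s\|\le2\|r_s-b_s\|$. Therefore $\|\Pi_\cS r\|\le4\eta+o(1)$, and $\eta$ is arbitrary.

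Now process the types in nondecreasing order. Suppose that all slices of the types already processed have norm at most $\delta=o(1)$. For the next type, let $\theta\to0$ so slowly that $\delta/\theta$ and $\|\Pi_\cS r\|/\theta$ both tend to $0$. Replace $r$ with $r-\Pi_\cS r$, which represents the same element. The slices of the current type now have norm at most $\theta$. By Lemma~\ref{lem:clean}, those of the earlier types still have norm $o(1)$.
\end{proof}

\begin{definition}
A \emph{$(K,\delta)$-model of degree $d$} consists of:
\begin{enumerate}
\item a quadratic partition of complexity $K$, with zooms $(Z_j)$;
\item for each $j$, a function $G_j=\I[a_j]$ on the Grassmannian $Z_j$, where $a_j$ is $\delta$-uniform with norm and arity at most $K$;
\item a function $\Psi$ which, on each cell, is a polynomial of degree at most $d$ in the active $G_j$, with coefficients bounded by $K$.
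\end{enumerate}
The model has \emph{error $\eps$} for $g$ if $\Pr[|g-\Psi|>\eps]\le\eps$. A sequence $g$ is \emph{$d$-regular} if for every $\eps>0$ it has $(O_\eps(1),o(1))$-models of degree $d$ with error $\eps$.
\end{definition}

Regular sequences are closed under linear combinations with bounded coefficients, and under approximation in probability. The product of a $d$-regular and a $d'$-regular sequence, both bounded in probability, is $(d+d')$-regular. For sums and products, take the disjoint union of the families.

\begin{lemma}\label{lem:glue}
Let $(Y_j)$ be a tame family of total measure $\lambda>0$, and let $g_j$ be a function on $Y_j$. Suppose that $g_j$ is $d$-regular for every sequence of choices of $j$. Then for every $\eps>0$ there are $K$ and $\delta=o(1)$ such that $g_j$ has a $(K,\delta)$-model of degree $d$ with error $\eps$, for all $j$ outside a set of total measure $\eps\lambda$.
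\end{lemma}
\begin{proof}
The weights $\mu(Y_j)/\lambda$ define a countably additive probability measure, the Loeb measure~\cite{Loeb}, on the ultraproduct of the index sets. Let $A_{K,m}$ be the ultraproduct of the sets of $j$ that have a $(K,1/m)$-model with error $\eps$. By assumption, the sets $\bigcap_mA_{K,m}$ increase with $K$ to the whole space. So for some $K$, every $A_{K,m}$ has measure greater than $1-\eps$. Now let $m\to\infty$ slowly.
\end{proof}

In this situation, the $Y_j$ together with the zooms of all these models form a tame family of total measure $O(\lambda)$. With the Gauss sums of the models, they define a quadratic partition, which we call the \emph{glued partition}.

\begin{prop}\label{prop:reg}
If $a$ is global of arity $d$, then $\I[a]$ is $d$-regular.
\end{prop}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By Lemma~\ref{lem:top} and induction, for global $a$ the function $\I[a]$ is $d$-regular if and only if $\I^\circ[a]$ is. By the norm bound in that lemma, the elements $a\in\mathbf G_d$ with $\I^\circ[a]$ $d$-regular form a closed subspace. So by Lemma~\ref{lem:span} it suffices to treat uniform and structured tensors.

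A uniform $\I[a]$ is its own model. So is a Gauss sum from (S3), after we truncate its large values. Case (S2) follows by induction.

In case (S1), \eqref{eq:proj} gives $\I[\Pi_\cS b]=\sum_{s\in\cS}1_{Z_s}\I[b_s]$. The nonempty $Z_s$ form a tame family. Indeed, those contained in a zoom of shape $(y',z')$ refine $O(1)$ slices $s'$ of that shape, and the heavy labels refining $s'$ satisfy $\sum_sp_{y,z}\theta^2\le p_{y',z'}\|b_{s'}\|^2$. Each $b_s$ restricts to a global tensor on $Z_s$ of arity less than $d$, so Lemma~\ref{lem:glue} applies by induction. On the glued partition, add the models of the active $Z_s$ if there are at most $J$ of them, and take $0$ otherwise. Choosing $J$ large, and then the error in Lemma~\ref{lem:glue} small, gives the required model.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:inv}}
To get an error relative to the variance, we prove Theorem~\ref{thm:inv} in a local form. The theorem itself follows from Lemma~\ref{lem:start} and the case of the single zoom $\Gr$.

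\begin{prop}\label{prop:local}
Let $g$ be a sum of $O(1)$ functions $\I[a]$, with $a$ global of arity at most $d$. Let $(Y_j)$ be a tame family of total measure $\lambda$, with union $U$, and let $\eps>0$. There are a quadratic partition of bounded complexity, in which $U$ is a union of cells, and Gaussian polynomials $p_X$ of degree at most $d$, such that
\[
\sum_{X\subseteq U}\mu(X)\,\BL(g|_X,p_X)\le\eps\lambda.
\]
\end{prop}
\begin{proof}
By Proposition~\ref{prop:reg}, Lemma~\ref{lem:glue} applies to the functions $g|_{Y_j}$. Take the glued partition, with zooms $(Z_j)$. On each cell in $U$, let $\Psi$ be the model of the first active $Y_j$ that has one, or $0$ if there is none. Then $|g-\Psi|\le\eps$ on $U$, outside a set of measure $2\eps\lambda$. For a large constant $J$, the cells with more than $J$ active zooms have total measure at most $\eps\lambda$. Moreover, $\sum_{1\le|\omega|\le J}\mu(Z_\omega)=O(\lambda)$. After rescaling $\eps$, it therefore suffices to show, for every sequence of sets $\omega$ with $|\omega|\le J$, that
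\begin{equation}\label{eq:goal}
\sum_{X\text{ with active set }\omega}\mu(X)\,\BL(\Psi|_X,p_X)=o(\mu(Z_\omega)).
\end{equation}

On $Z_\omega$, the vector $\mathbf G=(G_j)_{j\in\omega}$ consists of uniform sums. Let $\boldsymbol\Gamma$ be a centered Gaussian vector with $\var(t\cdot\boldsymbol\Gamma)=\sigma^2(t\cdot\mathbf G|_{Z_\omega})$ for all $t$. Define $p_X$ by substituting $\boldsymbol\Gamma$ for $\mathbf G$ in the polynomial $\Psi|_X$.

Fix $t\in\R^\omega$. By Lemmas~\ref{lem:sieve} and~\ref{lem:blind}, applied on $Z_\omega$, every bounded function $\phi$ of $(S_j)_{j\in\omega}$ satisfies
\[
\E\bigl[1_{\omega(L)=\omega}\,\phi\,(e^{\ii t\cdot\mathbf G}-\E e^{\ii t\cdot\boldsymbol\Gamma})\bigr]=o(\mu(Z_\omega)).
\]
Choosing the phase of $\phi$ separately on each cell, we get
\begin{equation}\label{eq:test}
\sum_X\mu(X)\bigl|\E_X\psi(\mathbf G)-\E\psi(\boldsymbol\Gamma)\bigr|=o(\mu(Z_\omega))\qquad\text{for }\psi(u)=e^{\ii t\cdot u}.
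\end{equation}
The test functions needed for~\eqref{eq:goal} are bounded $1$-Lipschitz functions of polynomials with bounded degree and coefficients. They are equicontinuous on every fixed box. By Fej\'er's theorem, they can be approximated on the box, to any fixed accuracy, by trigonometric polynomials that are bounded by $1$ and have frequencies in one fixed finite set. Since $\mathbf G|_{Z_\omega}$ and $\boldsymbol\Gamma$ have bounded second moments, \eqref{eq:test} implies~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a sequence of counterexamples. We may assume that $\alpha=\E f\le1/2$, so that $\var(f)\ge\alpha/2$. Write $W=W^{>d}[f]$. It suffices to find $h$ of bounded complexity with $\Pr[f\ne h]\le O(\sqrt d\,W+\eps\alpha)$, with an absolute implied constant.

Take $r,\theta$ from Theorem~\ref{thm:kms}. As long as the uncovered part of the support of $f$ has density greater than $\theta$ in some zoom of order at most $r$, add that zoom to a family $(Y_j)$. The newly covered sets are disjoint, so $\theta\sum_{Y_j\subseteq Y}\mu(Y_j)\le\E[f1_Y]$ for every zoom $Y$. Thus the family is tame, and its total measure is $\lambda\le\alpha/\theta$. Let $U$ be its union, and let $f_0=f(1-1_U)$. By Theorem~\ref{thm:kms},
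\[
\E f_0=\langle f_0,f\rangle\le\|P_{\le d}f_0\|\|f\|+\|f_0\|\sqrt W\le\sqrt{\E f_0}\,\bigl(\sqrt{\eps\alpha}+\sqrt W\bigr).
\]
Hence $\E f_0\le2\eps\alpha+2W$. We set $h=0$ outside $U$.

Let $\Delta(u)$ be the squared distance from $u$ to $\{0,1\}$, and let $p$ be a Gaussian polynomial of degree at most $d$. The rounding of $p$ to $\{0,1\}$ has weight at most $\E\Delta(p)$ above degree $d$. By Theorem~\ref{thm:kko}, some $b\in\{0,1\}$ therefore satisfies $\E\min((p-b)^2,1)\le C_0\sqrt d\,\E\Delta(p)$, where $C_0\ge1$ is absolute. We claim that for a large enough $R=R(d,\eps\theta)$,
\begin{equation}\label{eq:gauss}
\E\min((p-b)^2,1)\le C_0\sqrt d\,\E\min(\Delta(p),R)+\eps\theta .
\end{equation}
This is trivial if the expectation on the right is at least $1$. Otherwise, $\Pr[\Delta(p)\ge R_0]\le1/R_0$ for all $R_0\le R$. Gaussian hypercontractivity gives $\E p^4\le9^d(\E p^2)^2$. Taking $R_0=4\cdot9^d$ and applying the Paley--Zygmund inequality, we get $\E p^4=O_d(1)$. The truncation then costs $O_d(1/R)$, which proves~\eqref{eq:gauss}.

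Take $g$ from Lemma~\ref{lem:start}, so that $\E\Delta(g)\le\|f-g\|^2\le2W+o(\alpha)$. Apply Proposition~\ref{prop:local} with an error that is small in terms of $d,R,\eps\theta$. On each cell $X\subseteq U$, let $h$ be the value $b$ associated with $p_X$. Both sides of~\eqref{eq:gauss} are expectations of bounded Lipschitz functions, so summing over the cells gives
\[
\E[1_U\min((g-h)^2,1)]\le C_0\sqrt d\,\E\Delta(g)+2\eps\alpha .
\]
Finally, $1_{f\ne h}\le2\min((g-h)^2,1)+2(f-g)^2$. Together with the bound on $\E f_0$, this completes the proof.
\end{proof}

\section{Discussion and Open Problems}
The main question left open is quantitative: how does $K$ depend on $d$ and $\eps$? We also do not know whether the converse holds, that is, whether every quadratic pseudo-junta of complexity $K$ has weight at most $\eps$ above some degree $d(K,\eps)$. Proposition~\ref{prop:ex} shows that Gauss sums are needed in the linear form of our theorem. We expect that the same example is far from every pseudo-junta defined by zooms alone, but we have not proved this. Finally, it is natural to expect the same results over every fixed finite field, where discriminants should play the role of Arf invariants in odd characteristic.

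\appendix
\section{Missing Proofs}\label{app}
\subsection{Proof of Lemma~\ref{lem:start}}
Lift $f$ to $F\colon V^\ell\to[-1,1]$, with $F=0$ on matrices that do not have full rank. Let $F^{=e}$ be the part of its Fourier expansion on characters of rank $e$, and let $g=F^{\le d}=\sum_{e\le d}F^{=e}$. We first show that, on $\Gr$,
\begin{equation}\label{eq:transfer}
\|P_{\le d}f-F^{\le d}\|_2=o(\|f\|_2).
\end{equation}
Let $\tilde TF(M)=\E F(M+u\otimes\alpha)$, with $u\in V$ and $\alpha\in\F^\ell$ uniform. This operator multiplies $F^{=e}$ by $2^{-e}$. The normalized adjacency operator $T$ of the Grassmann graph has eigenvalue $2^{-e}+o(1)$ at level $e$, uniformly in $e$; see \cite[Equation (4)]{FI}.

From a matrix of full rank, a step of $\tilde T$ keeps the span or lowers the rank with probabilities that are $o(1)$ and do not depend on the matrix. Otherwise it moves the span to a uniform neighbor. By Jensen's inequality and reversibility, $\tilde TF$ has norm $o(\|f\|_2)$ on the matrices of lower rank. Thus $\tilde TF$ differs from the lift of $Tf$ by $o(\|f\|_2)$, and the same holds for any fixed polynomial in the two operators. To get~\eqref{eq:transfer}, approximate by polynomials a continuous function that equals $0$ on $[-1,0.6\cdot2^{-d}]$ and $1$ on $[0.9\cdot2^{-d},1]$.

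Since $F$ is $\GL_\ell$-invariant, $\widehat F(\zeta)$ depends only on the span of $\zeta\in(V^*)^\ell$, and we write it as a function of that span. We have $|\GL_e|F^{=e}=\I^\circ[a]$, where $\widehat a(\zeta)=2^{\ell e/2}\widehat F(\langle\zeta\rangle)$ for independent $e$-tuples $\zeta$, and $\widehat a(\zeta)=0$ otherwise. By Lemma~\ref{lem:top}, it remains to show that $a$ is global.

We claim that for every bounded invariant $F$, and every $H\le V^*$ of dimension $z$,
\begin{equation}\label{eq:four}
\sum_\zeta\widehat F(H+\langle\zeta\rangle)^2=O(2^{-\ell(k+2z)}),
\end{equation}
where $\zeta$ ranges over the $k$-tuples that are independent modulo $H$. We use induction on $z$. The restriction of $F$ to $(H^\perp)^\ell$ is bounded and invariant, and its Fourier coefficient at $(\zeta,0,\dots,0)$ is
\[
\sum_{H'\le H}N_{H'}\sum_{\eta\in H^k}\widehat F(H'+\langle\zeta+\eta\rangle).
\]
Here $N_{H'}=\Theta(2^{\ell\dim H'})$ counts the $(\ell-k)$-tuples that span $H'$. By Parseval's identity and invariance, this expression has $\ell_2$ norm $O(2^{-\ell k/2})$ as a function of $\zeta$. By induction, so does each term with $H'\ne H$. Hence so does the term $H'=H$, which proves~\eqref{eq:four}.

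As $a$ is $\GL_e$-invariant, we need only consider slices in the standard basis. Take a label $s=(x,\xi)$, and put $k=e-y-z$. The coefficient $\widehat{a_s}(\zeta)$ vanishes unless $(\xi,\zeta)$ is independent. In that case, with $S=\langle\xi,\zeta\rangle$,
\[
\widehat{a_s}(\zeta)=2^{\ell(k+2z)/2}\sum_{\eta\in(V^*)^y\text{ independent mod }S}\chi_\eta(x)\widehat F(S+\langle\eta\rangle).
\]
Apply M\"obius inversion to the space of linear relations of $\eta$ modulo $S$. After a change of basis, each of the $O(1)$ resulting sums has $\eta=(\eta',\eta'')$ and $x=(x',x'')$, with $\eta'$ unrestricted and the entries of $\eta''$ in $S$. Such a sum equals $\widehat{F^{x'}}(S)\sum_{\eta''}\chi_{\eta''}(x'')$, where $F^{x'}$ is $F$ with its first columns fixed to $x'$. The last factor is $O(1)$, and $x'$ does not depend on $\zeta$. Applying~\eqref{eq:four} to $F^{x'}$ gives $\|a_s\|=O(1)$.\qed

\subsection{Proof of Proposition~\ref{prop:ex}}
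\emph{Part 1.} Let $n=2\ell$, and choose $a\colon V\to\{\pm1\}$ at random. By Hoeffding's inequality and a union bound over the $2^{O(n^2)}$ pairs $(\Lambda,Q)$, we may assume that $|\langle a,q\rangle|=O(n2^{-n/2})\|q\|$ for all quadratic functions $q$, including characters. So $a$ is uniform, and $G=\I[a]$ is asymptotically a standard Gaussian.

Put $f=1_{G>0}$. Polynomials of degree $d$ in $G$ lie in $J_{\le d}$, and a half-line has Hermite weight $O(d^{-1/2})$ above degree $d$. This gives the tail bound. By Proposition~\ref{prop:elem} and Lemma~\ref{lem:blind}, $G$ is asymptotically independent of $h$, so $\Pr[f\ne h]=\frac12+o(1)$.

\medskip\noindent\emph{Part 2.} Let $\ell$ be even, let $n=4\ell^2$, and let $Q(x)=\sum_jx_{2j-1}x_{2j}$. Orthogonality now refers to the polarization of $Q$. Put
\[
S(L)=2^{-\ell/2}\sum_{x\in L}(-1)^{Q(x)},\qquad k(L)=\dim(L\cap L^\perp).
\]
The number $k$ is even. We have $S^2=2^k$ if $Q$ vanishes on $L\cap L^\perp$, and $S=0$ otherwise. Let $f'=\frac12(1+S)1_{k=0}$, which is the indicator that $Q|_L$ is nondegenerate with Arf invariant zero.

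We have $S\in J_{\le1}$ and $2^k=\sum_x1_{x\in L}1_{L\subseteq x^\perp}\in J_{\le2}$. Hence
\[
g_m=\frac{1+S}2\prod_{t=1}^m\frac{4^t-2^k}{4^t-1}
\]
lies in $J_{\le2m+1}$, and it agrees with $f'$ whenever $k\le2m$. There are $O(2^{r(n-r)-r(r-1)/2})$ subspaces $A\subseteq A^\perp$ of dimension $r$, and $Q$ vanishes on $O(2^{r(n-r)-r(r+1)/2})$ of them. Each has $\mu([A,A^\perp])=O(2^{-r(n-r)})$. All these constants are absolute, so $\E[(1+S)^21_{k=2j}]=O(2^{-2j^2+j})$. For $k=2j>2m$, the square of the product is $O(2^{4jm-2m(m+1)})$. Therefore
\[
W^{>2m+1}[f']\le\|f'-g_m\|_2^2\le O(1)\sum_{j>m}2^{-2(j-m)^2-2m+j}=O(2^{-m}).
\]

Next, let $\sigma=S1_{k=0}\in\{0,\pm1\}$. We claim that $\sigma$ has mean $o(1)$ on every zoom $[A,B]$ of bounded order. Generate $L$ from a basis of $A$ and independent uniform vectors $v_j\in B$. Expand $S$ as a sum over linear combinations $x$ of these generators. The terms with $x\in A$ contribute $O(2^{-\ell/2})$. For the other terms, expand $1_{k=0}$ into at most $2^{\ell^2}$ characters of the Gram matrix. If $x$ involves $v_j$, then the resulting phase is $Q(v_j)$ plus an affine function of $v_j$, and so has mean $O(2^{-n/2})$. These terms contribute $O(2^{\ell/2+\ell^2-n/2})=o(1)$, which proves the claim.

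By~\eqref{eq:zoom}, $\E[2^k-1]=2+o(1)$, so $\Pr[k=0]\ge\frac13-o(1)$. Since $\E\sigma=o(1)$, it follows that $\E f'\ge\frac16-o(1)$. Finally,
\[
\Bigl\|f'-\sum_jc_j1_{Z_j}\Bigr\|_1\ge\Bigl\langle f'-\sum_jc_j1_{Z_j},\,\sigma\Bigr\rangle=\E f'-o(1)\ge\frac16-o(1).\qed
\]
\end{document}
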